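\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
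\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[The exact Hausdorff measure of the LQG metric]{The exact Hausdorff measure of the Liouville quantum gravity metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $\gamma\in(0,2)$, the area measure of $\gamma$-Liouville quantum gravity (LQG) is a deterministic multiple of the Hausdorff measure of the $\gamma$-LQG metric in the gauge $r^{d_\gamma}\log\log(1/r)$, where $d_\gamma$ is the dimension of the metric. This extends a theorem of Le Gall for the Brownian sphere, which is the case $\gamma=\sqrt{8/3}$. The two measures are identified by the uniqueness argument that Miller and Schoug gave for the volume measure on conformal loop ensembles. To apply it, we prove exponential upper and lower bounds for the probability that a metric ball has an unusually large volume. These bounds also give a law of the iterated logarithm for volumes of balls and the exact order of their uniform upper envelope.
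\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\emph{Liouville quantum gravity} (LQG) with parameter $\gamma\in(0,2)$ is the random geometry formally given by the metric tensor $e^{\gamma h}(dx^2+dy^2)$, where $h$ is a Gaussian free field (GFF). Its area measure $\mu_h$ is a Gaussian multiplicative chaos \cite{kahane,ds}. Its distance function $D_h$ was constructed much later, by a separate approximation \cite{dddf,gm}. The metric $D_h$ has a deterministic Hausdorff dimension $d=d_\gamma>2$ \cite{dg,gp}. The value of $d_\gamma$ is known only for $\gamma=\sqrt{8/3}$, where it is $4$ and LQG is equivalent to Brownian geometry \cite{ms,gm}.

On a smooth surface, area is the two-dimensional Hausdorff measure of the distance. Le Gall \cite{legall} proved that the volume measure of the Brownian sphere is also a multiple of a Hausdorff measure, with gauge $r^4\log\log(1/r)$. His proof uses the Brownian snake, which has no known counterpart for the other values of $\gamma$. For these it has, to our knowledge, remained open whether $\mu_h$ is a Hausdorff measure of $D_h$ in any gauge. We prove that it is, and that the correction to $r^d$ is the same for all $\gamma$.

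By a \emph{field} on $\C$ (resp.\ on a bounded domain) we mean a whole-plane (resp.\ zero-boundary) GFF plus a continuous function, which may be random.

\begin{defin}\label{def:hausdorff}
Let $\phi(0)=0$ and $\phi(r)=r^d\ell(r)$ for $r>0$, where $\ell(r)=\log\log(1/r)$ for $r\le e^{-e}$ and $\ell(r)=1$ otherwise. For a field $g$ and a Borel set $E$ in its domain, let
\[
\CH_g(E)=\lim_{\delta\to0}\ \inf\Big\{\sum_i\phi(\diam S_i):E\subseteq\bigcup_iS_i,\ \diam S_i\le\delta\Big\},
\]
where the covers are countable and diameters are measured with $D_g$.
\end{defin}

\begin{thm}\label{thm:main}
For each $\gamma\in(0,2)$ there is a deterministic constant $K\in(0,\infty)$ such that, for every field $g$, it is a.s.\ the case that
\[
\CH_g(E)=K\mu_g(E)\quad\text{for all Borel sets }E.
\]
\end{thm}

\begin{rmk}
The statement is local. By absolute continuity it therefore holds for quantum spheres and cones, and in the interior of quantum disks and wedges. It implies that the $d$-dimensional Hausdorff measure of $D_g$ vanishes. The constant $K$ depends on the normalization of the metric, and we do not compute it.
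\end{rmk}

Our identification step follows the work of Miller and Schoug \cite{msch} on conformal loop ensembles (CLE). They showed that a measure which is determined by a CLE, is conformally covariant, respects the Markov property and has locally finite mean is unique up to a constant. The reason is that covariance fixes the intensity of the measure. The Markov property then fixes its conditional intensity given an exploration along finitely many lines, and these conditional intensities form a martingale which converges to the measure. We run this argument with the GFF in place of the CLE. Since $\CH_g$ inherits locality and covariance from the metric, this reduces Theorem~\ref{thm:main} to two estimates in which constants do not matter: $\CH_g$ is non-zero, and its mean is locally finite.

Most of the paper is devoted to these two estimates. Both express that, at a typical point, the cost for a ball of radius $r$ to have volume $Nr^d$ is exponential in $N$. They also give the following result. We write $\CB_r(z)$ for the open metric ball of radius $r$ centered at $z$.

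\begin{thm}\label{thm:volumes}
Let $\gamma\in(0,2)$ and let $h$ be a whole-plane GFF. There are deterministic constants $K',c,C\in(0,\infty)$ such that the following hold a.s.
\begin{enumerate}[(i)]
\item For $\mu_h$-a.e.\ $z$,
\[
\limsup_{r\to0}\frac{\mu_h(\CB_r(z))}{r^d\log\log(1/r)}=K'.
\]
\item For every compact set $E$ with non-empty interior,
\[
c\le\limsup_{r\to0}\ \sup_{z\in E}\frac{\mu_h(\CB_r(z))}{r^d\log(1/r)}\le C.
\]
\end{enumerate}
\end{thm}

\subsection*{Related work}
Apart from \cite{legall}, the closest results are those of Ang, Falconet and Sun \cite{afs} and of Gwynne and Sung \cite{gs}. In \cite{afs} it is proved that volumes of metric balls have moments of all orders, and that $\mu_h(\CB_r(z))=r^{d+o(1)}$ locally uniformly. We take from \cite{afs} the idea of grouping points hierarchically and turning a bound on their distances into a bound on averages of the field. What is new here is the growth rate $C^pp!$ for the $p$th moment, and a matching construction of large balls. In \cite{gs}, the mating of trees is used to recover $\mu_h$ as a Minkowski content of $D_h$, so it was known that the metric determines the measure. Minkowski content uses balls of a single radius and does not detect the rare scales which produce the factor $\log\log(1/r)$.

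The identification in \cite{gs} also goes through an axiomatic characterization of $\mu_h$, based on Shamov's work \cite{shamov}. Our Proposition~\ref{prop:unique} is a variant of these characterizations, and we claim no novelty for its statement. The scheme of pairing a density theorem with a covering by exceptional balls is classical \cite{rt,taylor}. Among Euclidean fractals, an exact gauge for SLE was recently found in \cite{openai}, and Zhan \cite{zhan} identified the resulting measure with the natural parameterization. Miller and Yuan \cite{my} realized the gasket measure of \cite{msch} as a Minkowski content. We do not use these last three works.

\subsection*{Outline}
Section~\ref{sec:prel} collects the facts we need about the GFF and LQG. In Section~\ref{sec:upper} we bound the volumes of balls from above, which shows that $\CH_h$ is non-zero. In Section~\ref{sec:finite} we construct balls of large volume and deduce that $\CH_h$ has finite mean. Section~\ref{sec:unique} contains the uniqueness argument and the proofs of the two theorems.

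\section{Preliminaries}\label{sec:prel}

We fix $\gamma\in(0,2)$ and set $\xi=\gamma/d$ and $Q=2/\gamma+\gamma/2$. Note that $\gamma<2<Q<4/\gamma$ and $\gamma Q=2+\gamma^2/2$. We write $B(x,s)$ for an open Euclidean disk, $\D=B(0,1)$ and $U_0=B(0,1/8)$. If $B=B(x,s)$ then $tB=B(x,ts)$. The constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $\gamma$ and on the normalization of the metric.

\subsection{Gaussian free field}
See \cite{sheffield,ds} for background. From now on $h$ is the whole-plane GFF with average zero on $\partial\D$. Its covariance is $-\log|z-w|+\log_+|z|+\log_+|w|$. We write $(h,\omega)$ for its integral against a measure $\omega$, and $h_s(x)$ for its average on $\partial B(x,s)$. If $B(x,s)\subseteq\D$ then $\Var h_s(x)=\log(1/s)$. For all $x$ and $s$, the field
\[
h^{x,s}=h(x+s\,\cdot)-h_s(x)
\]
has the law of $h$.

The Markov property states that for open $V\subseteq\D$ we have $h=h^V+\Fh$. Here $h^V$ is a sum of independent zero-boundary GFFs on the components of $V$, and $\Fh$ is independent of $h^V$, harmonic in $V$, and equal to $h$ outside $\ol V$. The same holds for a zero-boundary GFF on $\D$. For $V=\D$ we write $h^0=h^V$, and then
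\begin{equation}\label{eq:fourier}
\Fh(w)=\sum_{n\ge1}n^{-1/2}\re(\zeta_nw^n),\qquad w\in\D,
\end{equation}
where the real and imaginary parts of the $\zeta_n$ are independent standard Gaussians.

We use two standard Gaussian facts. The first is the Cameron--Martin theorem: if $Z$ is a Gaussian linear functional of $h$, then weighting by $e^Z/\E[e^Z]$ adds the function $\Cov(h(\cdot),Z)$ to $h$. Likewise, let $f\in H_0^1(\D)$ and $\|f\|_\nabla^2=\frac1{2\pi}\int|\nabla f|^2$. Then the density of the law of $h^0+f$ with respect to that of $h^0$ has $L^2$ norm $\exp(\|f\|_\nabla^2/2)$, and the two laws are within total variation distance $\|f\|_\nabla$.

The second is concentration \cite[Chapter~2]{at}. If $S$ is the maximum of a continuous centered Gaussian process on a compact set, with pointwise variance at most $v$, then $\E[S]<\infty$ and
\begin{equation}\label{eq:concentration}
\E[e^{tS}]\le\exp\big(t\E[S]+t^2v/2\big),\qquad t\ge0.
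\end{equation}

\begin{lem}\label{lem:mixing}
Let $x\in\C$, $s>0$ and $0<t\le1/4$. Let $F$ and $F'$ be events determined by the restrictions of $h$, modulo additive constant, to $\C\setminus\ol{B(x,s)}$ and $B(x,ts)$ respectively. Then $|\p[F\cap F']-\p[F]\p[F']|\le Ct$.
\end{lem}
\begin{proof}
We may take $B(x,s)=\D$. Let $\chi$ be a smooth cutoff which equals $1$ on $B(0,t)$, is supported in $B(0,2t)$, and satisfies $|\nabla\chi|\le2/t$. As $\Fh(0)=0$, we have $\|\chi\Fh\|_\nabla\le Ct\sup_{B(0,1/2)}|\nabla\Fh|$, which has mean at most $Ct$. On $B(0,t)$ we have $h=h^0+\chi\Fh$. Hence $\p[F'\mid\Fh]$ is within $\|\chi\Fh\|_\nabla$ of the constant $\p[h^0\in F']$. The lemma follows because $F$ is determined by $\Fh$.
\end{proof}

\subsection{The LQG measure and metric}\label{subsec:lqg}
For a field $g$ on $U$, the measure $\mu_g$ is the a.s.\ vague limit of $\epsilon^{\gamma^2/2}e^{\gamma g_\epsilon(z)}dz$ along dyadic $\epsilon\to0$. It has no atoms and charges every open set. If $g$ is a zero-boundary GFF on a simply connected domain $U$, the intensity $\E[\mu_g]$ has density $\CR(z;U)^{\gamma^2/2}$, where $\CR$ is the conformal radius. The intensity of $\mu_h$ on $\D$ is Lebesgue measure.

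The metric $D_g$ is a measurable function of $g$. It is a length metric and induces the Euclidean topology. For a subdomain $V$, we let $D_g(z,w;V)$ be the infimum of the lengths of paths in $V$ from $z$ to $w$. The following hold a.s.; see \cite{ds} for the measure and \cite{gm,gmconf} for the metric.
\begin{itemize}
\item \textbf{Locality.} For a deterministic subdomain $V$, we have $D_{g|_V}=D_g(\cdot,\cdot;V)$ and $\mu_{g|_V}=\mu_g|_V$.
\item \textbf{Weyl scaling.} Simultaneously for all continuous $f$, the $D_{g+f}$-length of a path is the integral of $e^{\xi f}$ against its $D_g$-length, and $\mu_{g+f}=e^{\gamma f}\mu_g$.
\item \textbf{Coordinate change.} Let $\psi\colon V\to U$ be a deterministic conformal map and $\wt g=g\circ\psi+Q\log|\psi'|$. Then $\psi$ is an isometry from $D_{\wt g}$ to $D_g$, and it maps $\mu_{\wt g}$ to $\mu_g$.
\end{itemize}
Set
\[
\Lambda(x,s)=s^{\xi Q}e^{\xi h_s(x)},\qquad
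\Delta(x,s)=\Lambda(x,s)^{-1}\sup_{z,w\in\ol{B(x,s)}}D_h(z,w;B(x,2s)).
\]
Passing from $h^{x,s}$ to $h$ by the map $w\mapsto x+sw$ multiplies distances by $\Lambda(x,s)$ and areas by $\Lambda(x,s)^d$. In particular the law of $\Delta(x,s)$ does not depend on $x$ or $s$. The only quantitative facts about the metric that we use are \cite[Propositions~3.1 and~3.9]{dfgps}, which give
\begin{align}
\E\big[D_h(\partial B(0,1/2),\partial\D)^{-q}\big]&<\infty\quad\text{for all }q>0,\label{eq:crossing}\\
\E\big[\Delta(0,1)^q\big]&<\infty\quad\text{for }0<q<4d/\gamma^2.\label{eq:diameter}
\end{align}

\begin{lem}\label{lem:singular}
There is $\tau\in(0,1)$ with the following property. Let $\sigma\in\{0,\gamma\}$, $0<\epsilon\le s\le1/2$ and $g=h-\sigma\log\max(|\cdot|,\epsilon)$. Then
\[
\E\Big[\sup_{z,w\in\ol{B(0,s)}}D_g(z,w;B(0,3s/2))^\tau\Big]\le Cs^c.
\]
\end{lem}
\begin{proof}
Cover $\ol{B(0,s)}$ by $\ol{B(0,\epsilon/2)}$ and, for each $n\ge0$ with $t=2^{-n}s\ge\epsilon/2$, by a bounded number of closed disks of radius $t/8$ centered in $\{t/2\le|w|\le t\}$. Let $\ol{B(y,\rho)}$ be one of the disks of this cover. Then $B(y,2\rho)\subseteq B(0,3s/2)$, and $g-h\le\gamma\log(1/\rho)$ on $B(y,2\rho)$. By connectedness, the supremum in the lemma is at most the sum over the cover of
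\[
\rho^{\xi(Q-\gamma)}e^{\xi h_\rho(y)}\Delta(y,\rho).
\]
By Cauchy--Schwarz and \eqref{eq:diameter}, the $\tau$th moment of this term is at most $C\rho^{\tau\xi(Q-\gamma)-\tau^2\xi^2}$. The exponent is positive for small $\tau$. We conclude by the subadditivity of $x\mapsto x^\tau$.
\end{proof}

\subsection{Hausdorff measure and upper density}
The gauge $\phi$ is continuous and increasing. We have $\phi(\lambda r)\le\lambda^d\phi(r)$ for $\lambda\ge1$, and $\phi(\lambda r)/\phi(r)\to\lambda^d$ as $r\to0$ for each $\lambda>0$. For a field $g$, define
\[
\Theta_g(z)=\limsup_{r\to0}\frac{\mu_g(\CB_r(z))}{\phi(r)}.
\]
The limit may be taken along rational $r$, so $\Theta_g(z)$ is jointly measurable. For compact $E$, the value of $\CH_g(E)$ can be computed from finite covers by finite unions of rational disks, so it is a random variable. Thus $\CH_g$ is a random measure once it is known to be a.s.\ locally finite.

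\begin{lem}\label{lem:mass}
For all $t>0$ and all Borel sets $E$, we have $\mu_g(E\cap\{\Theta_g<t\})\le t\CH_g(E)$.
\end{lem}
\begin{proof}
Let $G_n$ be the set of $z$ with $\mu_g(\CB_r(z))\le t\phi(r)$ for all $r\le1/n$. If $S$ meets $G_n$ and $\diam S<1/n$, then $\mu_g(\ol S)\le t\phi(\diam S)$. Hence $\mu_g(E\cap G_n)\le t\CH_g(E)$. Now let $n\to\infty$.
\end{proof}

\begin{lem}\label{lem:covariance}
The measures $\CH_g$ and $\Theta_g\mu_g$ satisfy the same locality, Weyl scaling and coordinate change rules as $\mu_g$.
\end{lem}
\begin{proof}
Both are defined from the metric measure space, which gives the coordinate change rule. Since $D_g$ is a length metric inducing the Euclidean topology, each point of a subdomain $V$ has a neighborhood on which $D_g=D_g(\cdot,\cdot;V)$. This gives locality.

Let $f$ be continuous and $\delta>0$. For the same reason, each $z$ has a neighborhood on which $D_{g+f}/D_g$ lies between $e^{\xi(f(z)-\delta)}$ and $e^{\xi(f(z)+\delta)}$. As $\xi d=\gamma$, on this neighborhood $\CH_{g+f}$ lies between $e^{\gamma(f(z)-\delta)}\CH_g$ and $e^{\gamma(f(z)+\delta)}\CH_g$. Partitioning into such neighborhoods and letting $\delta\to0$ gives $\CH_{g+f}=e^{\gamma f}\CH_g$. The same comparison, together with $\mu_{g+f}=e^{\gamma f}\mu_g$, gives $\Theta_{g+f}=\Theta_g$.
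\end{proof}

\section{Upper bound for the volumes of metric balls}\label{sec:upper}

In this section we prove the following exponential moment bound.

\begin{prop}\label{prop:exp}
There are $c_0,C>0$ such that for all $r\le1/10$,
\[
\E\int_{U_0}\exp\Big(c_0r^{-d}\mu_h(\CB_r(z)\cap U_0)\Big)\,\mu_h(dz)\le C\log(1/r).
\]
\end{prop}

We will estimate the expected $\mu_h^{\otimes p}$-measure of the $p$-tuples of diameter less than $r$. Each point carries a logarithmic singularity of strength $\gamma$, so a tight cluster of $k$ points carries one of strength $k\gamma$. But a path of length less than $r$ crosses the annulus around the cluster, and this bounds the average of the field there. We use the bound to remove charge at every cluster, so that the strength never exceeds $2\gamma$. The annuli involved are disjoint, and each will cost only a constant factor.

\subsection{Crossings of disjoint annuli}
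Let $B=B(x,R)$. We call a probability measure $\omega$ on $\partial B$ \emph{admissible} if it is the exit distribution from $B$ of a Brownian motion whose starting distribution is supported in $\frac14B$. Write $\Phi_\omega(w)=-\int\log|w-y|\,\omega(dy)$. If the starting point is $y$, then
\[
\Phi_\omega(w)=\begin{cases}-\log|w-y|,&w\notin B,\\ -\log\big|R-(w-x)\ol{(y-x)}/R\big|,&w\in B.\end{cases}
\]
Averaging over $y$, every admissible $\omega$ satisfies
\begin{equation}\label{eq:potential}
\Phi_\omega\le-\log(3R/4),\qquad|\nabla\Phi_\omega(w)|\le\frac2{\max(R,|w-x|)}\quad(w\notin\partial B).
\end{equation}
By scaling and \eqref{eq:fourier}, we also have
\begin{equation}\label{eq:admissible}
\Var\big((h,\omega)-h_R(x)\big)\le\log(16/15).
\end{equation}

Associate with $B$ the closed annulus $A=\ol B\setminus\frac12B$ and the open annulus $V=2B\setminus\ol{\frac14B}$. For a field $g$ on a domain containing $V$, let $D_g(A)$ be the infimum of the lengths of paths in $A$ joining its two boundary circles. Set
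\[
Y(g)=\frac{R^{\xi Q}e^{\xi(g,\omega)}}{D_g(A)}.
\]
Since $\omega$ is supported in $A$, Weyl scaling gives, for continuous $f$,
\begin{equation}\label{eq:Yshift}
Y(g+f)\le e^{\xi\osc_Af}\,Y(g),\qquad\text{where }\osc_Af=\max_Af-\min_Af.
\end{equation}
By \eqref{eq:crossing}, \eqref{eq:admissible} and Cauchy--Schwarz, each positive moment of $Y(h)$ is bounded uniformly in $B$ and $\omega$.

\begin{lem}\label{lem:decouple}
For $1\le j\le n$, let $B_j$ be a disk with an admissible measure $\omega_j$, and define $A_j,V_j,Y_j$ as above. Suppose that the $V_j$ are disjoint subsets of $\D$. For each $q>0$ there is $C_q$, depending only on $q$ and $\gamma$, such that
\[
\E\Big[\prod_{j=1}^nY_j(h)^{q_j}\Big]\le C_q^{\,n}\qquad\text{for all }q_1,\dots,q_n\in[0,q].
\]
\end{lem}
\begin{proof}
Write $h=\sum_jh^{V_j}+\Fh$ and let $O_j=\osc_{A_j}\Fh$. By translation and scaling, all $O_j$ have the same law, which has all exponential moments by \eqref{eq:concentration}. By \eqref{eq:Yshift}, the ratio $Y_j(h)/Y_j(h^{V_j})$ lies between $e^{-\xi O_j}$ and $e^{\xi O_j}$. So each positive moment of $Y_j(h^{V_j})$ is bounded uniformly. These variables are independent of each other and of $\Fh$. It thus suffices to show that $\E[\exp(q\xi\sum_jO_j)]\le C_q^n$.

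The sum $\sum_jO_j$ is the maximum, over $x_j,y_j\in A_j$, of the Gaussian variable $\sum_j(\Fh(x_j)-\Fh(y_j))$. The standard deviation of this variable is the supremum of $\sum_j(f_j(x_j)-f_j(y_j))$ over smooth $f$ with $\|f\|_\nabla\le1$, where $f_j$ is the harmonic extension of $f|_{\partial V_j}$ to $V_j$. The mean value property for $\nabla f_j$ and the Dirichlet principle give
\[
|f_j(x_j)-f_j(y_j)|\le C\|\nabla f_j\|_{L^2(V_j)}\le C\|\nabla f\|_{L^2(V_j)},
\]
where $C$ is universal by scale invariance. As the $V_j$ are disjoint, Cauchy--Schwarz bounds the variance by $Cn$. Since $\E[\sum_jO_j]\le Cn$, the claim follows from \eqref{eq:concentration}.
\end{proof}

\subsection{The tree of clusters}\label{subsec:clusters}
Let $p\ge2$ and let $z=(z_1,\dots,z_p)$ have distinct coordinates. For non-empty $I\subseteq[p]=\{1,\dots,p\}$, set
\[
a_I=\max_{i,j\in I}|z_i-z_j|,\qquad b_I=\min_{i\in I,\,j\notin I}|z_i-z_j|\quad(I\ne[p]).
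\]
We write $a=a_{[p]}$ and abbreviate the subscript $\{i\}$ to $i$. Call $I\ne[p]$ a \emph{proper cluster} if $b_I\ge100a_I$. A \emph{cluster} is a proper cluster or the \emph{root} $[p]$. Every singleton is a cluster.

Two clusters are nested or disjoint. Otherwise $I\cap J$, $I\setminus J$ and $J\setminus I$ would all be non-empty, which would give $a_J\ge b_I\ge100a_I\ge100b_J\ge10^4a_J>0$. So the clusters form a tree whose leaves are the singletons. A cluster $I$ with $|I|\ge2$ is partitioned by its $m_I\ge2$ children. In particular there are fewer than $2p$ clusters.

Fix $\theta=\min(2\gamma,Q)\in(\gamma,4/\gamma)$ and let
\[
\beta(t)=tQ-\frac{t^2}2-2=\frac12(t-\gamma)\Big(\frac4\gamma-t\Big),\qquad\beta=\beta(\theta)>0.
\]
Let $\mathcal I$ be the set of proper clusters which are not singletons, and define
\[
W(z)=a^2\prod_{i=1}^pb_i^{-2}\prod_{I\in\mathcal I}\Big(\frac{a_I}{b_I}\Big)^{2+\beta}.
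\]

\begin{lem}\label{lem:ppoint}
Let $z\in U_0^p$ have distinct coordinates, and let $r>0$, $\theta_0\in(\gamma,\theta]$ and $\epsilon<\min_ib_i/32$. Let $F$ be the event that $D_h(z_i,z_j)<r$ for all $i,j$. Then
\[
\E\Big[\one_F\prod_{i=1}^p\epsilon^{\gamma^2/2}e^{\gamma h_\epsilon(z_i)}\Big]\le C^p\,r^{(p\gamma-\theta_0)/\xi}\,a^{\beta(\theta_0)}\,W(z).
\]
\end{lem}
\begin{proof}
\emph{Step 1: disks.} For a proper cluster $J$, let $x_J=z_{\min J}$, $R_J=b_J/8$ and $B_J=B(x_J,R_J)$. For the root, let $x_{[p]}=0$, $R_{[p]}=1$ and $B_{[p]}=\D$. If $J$ and $J'$ are distinct children of a cluster, then
\begin{equation}\label{eq:siblings}
|x_J-x_{J'}|\ge8\max(R_J,R_{J'}).
\end{equation}
If $J$ is a child of $I$ then $b_J\le a_I$, and so
\begin{equation}\label{eq:nested}
R_J\le a_I/8,\qquad2B_J\subseteq\tfrac14B_I,\qquad R_J\le R_I/8.
\end{equation}
For the inclusion, note that $2B_J\subseteq B(x_I,5a_I/4)$ and $R_I/4\ge3a_I$ if $I$ is proper, while $2B_J\subseteq B(0,3/16)$ if $I$ is the root. It follows that the annuli $V_J$ associated with the proper clusters are disjoint subsets of $\D$. Moreover $A_J$ separates the points of $J$ from the other points. Therefore
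\begin{equation}\label{eq:short}
D_h(A_J)<r\quad\text{on $F$, for every proper cluster }J.
\end{equation}

\emph{Step 2: averages of the field.} We define probability measures $\pi_I$ and $\omega_I$ recursively, starting from the leaves. Let $\pi_i$ be uniform on $\partial B(z_i,\epsilon)$. For $|I|\ge2$, let $\pi_I=m_I^{-1}\sum_J\omega_J$, where the sum is over the children of $I$. In both cases, let $\omega_I$ be the exit distribution from $B_I$ of Brownian motion started from $\pi_I$. It is admissible by \eqref{eq:nested} and the choice of $\epsilon$. Set
\[
X_I=(h,\omega_I)+Q\log R_I,\qquad Z_I=(h,\pi_I-\omega_I),\qquad u_I=\Cov(h(\cdot),Z_I)=\Phi_{\pi_I}-\Phi_{\omega_I}.
\]
The function $u_I$ is continuous and vanishes outside $B_I$. In $B_I$ it equals $\int G_I(\cdot,y)\pi_I(dy)$, where $G_I(w,y)\le\log(2R_I/|w-y|)$ is the Green's function of $B_I$.

If $J\subsetneq I$ or $J\cap I=\emptyset$, then neither $\pi_I$ nor $\omega_I$ charges the open disk $B_J$. Hence $\Cov(Z_I,Z_J)=\int u_J\,d(\pi_I-\omega_I)=0$, and the $Z_I$ are independent. For a leaf, $\Var Z_i=\log(R_i/\epsilon)$. For $|I|\ge2$, set
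\[
L_I=\frac1{m_I}\sum_J\log\frac{R_I}{R_J},
\]
the sum again being over the children. By the convexity of the Green energy and \eqref{eq:potential},
\begin{equation}\label{eq:variance}
\Var Z_I=\iint G_I\,d\pi_I\,d\pi_I\le\frac1{m_I}\sum_J\iint G_I\,d\omega_J\,d\omega_J\le L_I+\log(8/3).
\end{equation}
The definitions also give
\begin{equation}\label{eq:increment}
\frac1{m_I}\sum_JX_J-X_I=Z_I-QL_I.
\end{equation}

\emph{Step 3: removing charge.} Let $\theta_I$ be $\gamma$ for singletons, $\theta$ for $I\in\mathcal I$, and $\theta_0$ for the root. For a proper cluster $J$ with parent $I$, let $\alpha_J=\theta_J-\theta_I/m_I$. Since $\theta_I/m_I\le\gamma\le\theta_J$, we have $\alpha_J\in[0,\theta]$. Summing over the proper clusters gives $\sum_J\alpha_J=p\gamma-\theta_0$. Using \eqref{eq:increment} and comparing the coefficients of each $X_J$, we find that
\[
\gamma\sum_{i=1}^pX_i=\sum_{J\text{ proper}}\alpha_JX_J+\theta_0X_{[p]}+\sum_{|I|\ge2}\theta_I(Z_I-QL_I).
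\]
Let $Y_J$ be the quantity associated with $(B_J,\omega_J)$. By \eqref{eq:short}, $e^{\xi X_J}\le rY_J(h)$ on $F$. Also $h_\epsilon(z_i)=Z_i+X_i-Q\log R_i$. So the random variable in the lemma is at most
\begin{equation}\label{eq:pathwise}
r^{(p\gamma-\theta_0)/\xi}\prod_{i=1}^p\big(\epsilon^{\gamma^2/2}R_i^{-\gamma Q}\big)\prod_{|I|\ge2}e^{-\theta_IQL_I}\cdot e^Z\,\Psi(h),
\end{equation}
where
\[
Z=\sum_I\theta_IZ_I,\qquad\Psi(h)=e^{\theta_0(h,\omega_{[p]})}\prod_{J\text{ proper}}Y_J(h)^{\alpha_J/\xi}.
\]

\emph{Step 4: the shift.} By the Cameron--Martin theorem, $\E[e^Z\Psi(h)]=\E[e^Z]\,\E[\Psi(h+u)]$ with $u=\sum_I\theta_Iu_I$. We claim that $\osc_{A_J}u\le C$ for every proper cluster $J$.

Only the clusters $I\supseteq J$ contribute to $u$ on $A_J$. For $I=J$ we have $0\le u_J\le\log8$ on $A_J$. Suppose that $I\supsetneq J$, and let $J'$ be the child of $I$ containing $J$. We have $u_I=m_I^{-1}\sum_{J''}\Phi_{\omega_{J''}}-\Phi_{\omega_I}$, where $J''$ runs over the children of $I$. By \eqref{eq:potential} and \eqref{eq:siblings}, $|\nabla u_I|\le4/R_{J'}$ on $B_{J'}$. Hence $\osc_{A_J}u_I\le8R_J/R_{J'}$. By \eqref{eq:nested}, these bounds decay geometrically along the ancestors of $J$. This proves the claim.

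Since $u=0$ on $\partial\D$, \eqref{eq:Yshift} now gives $\Psi(h+u)\le C^p\Psi(h)$. By Cauchy--Schwarz, \eqref{eq:admissible} and Lemma~\ref{lem:decouple}, $\E[\Psi(h)]\le C^p$. By independence and \eqref{eq:variance},
\[
\E[e^Z]\le C^p\prod_{i=1}^p(R_i/\epsilon)^{\gamma^2/2}\prod_{|I|\ge2}e^{\theta_I^2L_I/2}.
\]
Thus the expectation of \eqref{eq:pathwise} is at most
\[
C^pr^{(p\gamma-\theta_0)/\xi}\prod_{i=1}^pR_i^{-2}\prod_{|I|\ge2}e^{-(2+\beta(\theta_I))L_I}.
\]
Finally, \eqref{eq:nested} gives $L_I\ge\log(b_I/a_I)$ for $I\in\mathcal I$ and $L_{[p]}\ge\log(1/a)$.
\end{proof}

\subsection{Counting configurations}
The next lemma is deterministic. Its proof uses two devices familiar from computational geometry: a random shift of the dyadic grid \cite{arora}, and the fact that $p$ points interact at only $O(p)$ pairs of scale and location \cite{ck}.

\begin{lem}\label{lem:count}
For all $p\ge2$, $s>0$ and $z_1\in\C$,
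\[
\int W(z)\,\one_{\{s/2<a\le s\}}\,dz_2\cdots dz_p\le C^pp!.
\]
\end{lem}
\begin{proof}
The function $W$ is translation invariant and homogeneous of degree $-2(p-1)$. So we may take $s=1$, and also integrate $z_1$ over $[1,2)^2$. All the points then lie in $[0,4)^2$. We consider the half-open dyadic subsquares of this square.

Let $S_i$ be the dyadic square containing $z_i$ with side length in $(b_i/4,b_i/2]$. It contains no other $z_j$, so the $S_i$ are disjoint. Let $\CT=\CT(z)$ be the set of dyadic squares which contain some $S_i$. This is a rooted tree with $p$ leaves. Write $\langle\cdot\rangle$ for the average over $z_1\in[1,2)^2$ with the differences $z_i-z_1$ held fixed. We claim that
\begin{equation}\label{eq:treesize}
\big\langle|\CT|\big\rangle\le\sum_{I\in\mathcal I}\log_2\frac{b_I}{a_I}+Cp.
\end{equation}
There are $21$ dyadic squares of side length at least $1$, so we need only count the $S\in\CT$ of side length $t=2^{-k}\le1/2$. Call such a square \emph{crowded} if there are $z_i\in S$ and $z_j$ with $t/2\le|z_i-z_j|\le101t$.

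We first count the crowded squares. Let $P_n=\{z_1\}$ for $n\le0$. For $n\ge1$, let $P_n\supseteq P_{n-1}$ be a maximal subset of $\{z_1,\dots,z_p\}$ with mutual distances greater than $2^{-n}$. If $S$ is crowded, then $z_i$ and $z_j$ are within distance $t/8$ of two distinct points of $P_{k+3}$. These are at distance at most $102t<2^{-(k-7)}$ from each other, so they are not both in $P_{k-7}$. Hence a point of $P_{k+3}\setminus P_{k-7}$ lies within distance $102t$ of $S$. A given point has this property for at most ten values of $k$, and for a bounded number of squares for each $k$. So at most $Cp$ squares are crowded.

Now suppose that $S\supseteq S_i$ is not crowded, and let $I=\{j:|z_j-z_i|<t/2\}$. Since $b_i<4t$, the nearest neighbor of $z_i$ belongs to $I$, so $|I|\ge2$. We have $a_I<t\le1/2<a$, so $I\ne[p]$. Also $b_I>100t$. Thus $I\in\mathcal I$, $a_I\le t\le b_I$, and $S$ contains a point of $I$. For a fixed $I\in\mathcal I$ and a dyadic $t\in[a_I,b_I]$, we have $t\le1$, so the configuration is uniformly shifted modulo $t\Z^2$. The average number of squares of side length $t$ containing a point of $I$ is therefore at most $(1+a_I/t)^2\le1+3a_I/t$. Summing over $t$ gives at most $\log_2(b_I/a_I)+7$. This proves \eqref{eq:treesize}.

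By \eqref{eq:treesize} and Jensen's inequality,
\[
\prod_{I\in\mathcal I}(a_I/b_I)^{2+\beta}\le C^p\big\langle2^{-(2+\beta)|\CT|}\big\rangle.
\]
The $b_i$ depend only on the differences $z_j-z_1$. So the integral in the lemma is at most
\[
C^p\int_{\{z_1\in[1,2)^2,\ 1/2<a\le1\}}2^{-(2+\beta)|\CT(z)|}\prod_{i=1}^pb_i^{-2}\,dz_1\cdots dz_p.
\]
Given $\CT$, there are $p!$ ways to label its leaves as $S_1,\dots,S_p$. Since $b_i^2$ exceeds the area of $S_i$, the integral of $\prod_ib_i^{-2}$ over the configurations with these labeled leaves is at most $1$.

It remains to show that $\sum_\CT2^{-(2+\beta)|\CT|}\le C^p$, where the sum is over trees with $p$ leaves. Cut $\CT$ just below each vertex with at least two children. This divides it into fewer than $2p$ chains, which are arranged as a rooted plane tree. There are at most $4^{2p}$ such plane trees. Given the preceding chain, a chain of $n$ squares can be chosen in at most $4^n$ ways. Hence the sum is at most $4^{2p}(\sum_{n\ge0}2^{-\beta n})^{2p}$.
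\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Let $p\ge2$ and $r\le1/e$. Let $O_r$ be the set of $z\in U_0^p$ with $D_h(z_i,z_j)<r$ for all $i,j$. For $\delta>0$, the part of $O_r$ where $\min_ib_i>\delta$ is open. Its $\mu_h^{\otimes p}$-measure is thus at most the lower limit of its measures under the approximations defining $\mu_h$. We apply Fatou's lemma and Lemma~\ref{lem:ppoint}, and then let $\delta\to0$, using that $\mu_h$ has no atoms. Together with Lemma~\ref{lem:count} for $s=2^{-k}$, this gives
\[
\E[\mu_h^{\otimes p}(O_r)]\le C^pp!\,r^{(p\gamma-\theta_0)/\xi}\sum_{k\ge0}2^{-k\beta(\theta_0)}\le C^pp!\,r^{d(p-1)}\,\frac{r^{-(\theta_0-\gamma)/\xi}}{\theta_0-\gamma}.
\]
Choosing $\theta_0=\gamma+(\theta-\gamma)/\log(1/r)$, we obtain
\[
\E[\mu_h^{\otimes p}(O_r)]\le C^pp!\,r^{d(p-1)}\log(1/r).
\]
Replacing $r$ by $2r$ and using the triangle inequality, we get for $r\le1/10$ that
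\[
\E\int_{U_0}\big(r^{-d}\mu_h(\CB_r(z)\cap U_0)\big)^{p-1}\mu_h(dz)\le C^pp!\log(1/r).
\]
This also holds for $p=1$. Multiply by $c_0^{p-1}/(p-1)!$ with $c_0=1/(2C)$ and sum over $p$.
\end{proof}

\begin{lem}\label{lem:upperdensity}
There is a deterministic $C$ such that a.s.\ $\Theta_h\le C$ holds $\mu_h$-a.e.\ in $U_0$, and
\[
\limsup_{r\to0}\ \sup_{|z|\le1/16}\frac{\mu_h(\CB_r(z))}{r^d\log(1/r)}\le C.
\]
\end{lem}
\begin{proof}
Let $r_n=e^{-n}$. By Proposition~\ref{prop:exp}, the set of $z\in U_0$ with $\mu_h(\CB_{r_n}(z)\cap U_0)>3c_0^{-1}r_n^d\log n$ has expected $\mu_h$-measure at most $Cn^{-2}$. So a.s., $\mu_h$-a.e.\ $z\in U_0$ lies in only finitely many of these sets. Small balls centered at $z$ lie in $U_0$, and the first claim follows by monotonicity in $r$.

Next, suppose that some ball $\CB_r(z)\subseteq U_0$ has measure at least $tr^d\log(1/r)$, where $t\ge1$. This ball is contained in $\CB_{2r}(w)$ for each of its points $w$. So the integral in Proposition~\ref{prop:exp}, at radius $2r$, is at least $r^{d-c_0t2^{-d}}\log(1/r)$. For a large constant $t$, this has probability at most $Cr$. The second claim follows from the Borel--Cantelli lemma along $(r_n)$.
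\end{proof}

\section{Finiteness of the Hausdorff measure}\label{sec:finite}

We now prove the first moment bound needed for the uniqueness argument.

\begin{prop}\label{prop:finite}
There is a deterministic $C$ such that a.s.\ $\CH_h(\ol{U_0})\le C\mu_h(B(0,1/2))$. In particular $\E[\CH_h(\ol{U_0})]<\infty$.
\end{prop}

We first construct, at a cost $e^{-CN}$, a ball whose volume is $N$ times the usual one. We then show that such balls, with $N$ of order $\log\log(1/r)$, cover all but a negligible part of $\ol{U_0}$.

\subsection{Balls of large volume}
For $T\ge2$, let $\mathbf A_T=\{e^{-T}<|w|<1\}$. Given $M\ge1$ and an integer $N\ge4$, we call a field $g$ on a domain containing $\mathbf A_T$ \emph{$(N,T)$-dense} if
\[
\mu_g\Big(\big\{w\in\mathbf A_T:D_g\big(w,\partial B(0,2e^{-T});\mathbf A_T\big)\le MN^{-\xi Q}\big\}\Big)\ge M^{-1}N^{1-\gamma Q}.
\]
This event is determined by $g|_{\mathbf A_T}$.

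\begin{lem}\label{lem:dense}
There are constants $M$ and $C_1$ such that for all $N\ge4$, $T\ge2$ and $\sigma\in\{0,\gamma\}$, the restriction of $h-\sigma\log|\cdot|$ to $\mathbf A_T$ is $(N,T)$-dense with probability at least $e^{-C_1N}$.
\end{lem}

The idea is to make the disk resemble a cone with angle of order $N$. We damp the first $N$ Fourier modes of the field on $\partial\D$, so that $N$ small disks along the circle have comparable LQG sizes. We then lower the field further inside, which brings all of these disks close to the center.

\begin{proof}
Let $g=h-\sigma\log\max(|\cdot|,e^{-T})$ on $\D$. It agrees on $\mathbf A_T$ with the field in the statement. In the notation of \eqref{eq:fourier}, set
\begin{align*}
\wt\Fh(w)&=\sum_{n\ge1}\max(n,N)^{-1/2}\re(\zeta_nw^n),\\
f(w)&=-(Q+1)\log\max\big(N(1-|w|),1\big),
\end{align*}
and $\wt g=g-\Fh+\wt\Fh+f$.

\emph{Step 1: the cost.} Replacing $\Fh$ by $\wt\Fh$ multiplies $\zeta_n$ by $\sqrt{n/N}$ for $n\le N$. The density of the new law of $(\zeta_n)$ with respect to the old one is at most $\prod_{n\le N}(N/n)\le e^N$. Also $f\in H_0^1(\D)$ and $\|f\|_\nabla^2\le(Q+1)^2N$. By the Cameron--Martin theorem and Cauchy--Schwarz,
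\[
\p[\wt g\text{ is dense}]\le e^N\p[g+f\text{ is dense}]\le e^{N+(Q+1)^2N/2}\,\p[g\text{ is dense}]^{1/2}.
\]
So it suffices to find $M$ for which $\wt g$ is dense with probability at least $1/2$.

\emph{Step 2: one ray.} Fix an angle $\vartheta$. Let $\delta_n=\frac12(\frac34)^n$ and $y_n=(1-\delta_n)e^{i\vartheta}$, so that $|y_{n+1}-y_n|=\delta_n/4$. Let $m$ be the largest index with $\delta_m\ge2/N$. Then $\delta_m<8/(3N)$. For $0\le n\le m$ we have $h_{\delta_n/4}(y_n)=h^0_{\delta_n/4}(y_n)+\Fh(y_n)$. Hence, on $B(y_n,\delta_n/2)$,
\begin{equation}\label{eq:whitney}
\Big|\wt g-\big(h-h_{\delta_n/4}(y_n)\big)+(Q+1)\log(N\delta_n)\Big|\le\Omega_n+C,
\end{equation}
where
\[
\Omega_n=\sup_{w\in B(y_n,\delta_n/2)}\big|h^0_{\delta_n/4}(y_n)+\Fh(y_n)-\Fh(w)+\wt\Fh(w)\big|.
\]
The function of $w$ inside the absolute value is harmonic, centered and Gaussian. Its variance on $B(y_n,3\delta_n/4)$ is bounded by a universal constant, because there
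\[
\Var h^0_{\delta_n/4}(y_n)\le\log8,\qquad\E|\nabla\Fh(w)|^2\le\frac{32}{\delta_n^2},\qquad\Var\wt\Fh(w)\le\frac1{N(1-|w|)}\le2.
\]
The mean value property then bounds $\E[\Omega_n]$. By \eqref{eq:concentration}, each exponential moment of $\Omega_n$ is bounded uniformly in $n$, $N$ and $\vartheta$.

Let $\mathcal L_\vartheta$ be the supremum of $D_{\wt g}(w,0;\D)$ over $w\in B(y_m,\delta_m/4)$. We join $w$ to $0$ through $y_m,y_{m-1},\dots,y_0$. By \eqref{eq:whitney} and Weyl scaling,
\begin{align*}
N^{\xi Q}\mathcal L_\vartheta\le{}&C\sum_{n=0}^m(N\delta_n)^{-\xi}e^{\xi\Omega_n}\Delta(y_n,\delta_n/4)\\
&+CN^{-\xi}\exp\Big(\xi\sup_{B(0,3/4)}|\wt\Fh-\Fh|\Big)D_g\big(y_0,0;B(0,3/4)\big).
\end{align*}
The sum has bounded mean, by Cauchy--Schwarz, \eqref{eq:diameter} with $q=2$, and the bound $\sum_{n\le m}(N\delta_n)^{-\xi}\le C$. In the last term, the supremum is at most $\sum_n|\zeta_n|(3/4)^n$, and the distance is controlled by Lemma~\ref{lem:singular} with $s=1/2$. So $N^{\xi Q}\mathcal L_\vartheta$ is tight, uniformly in $N$, $T$ and $\vartheta$. By \eqref{eq:whitney} we also have
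\[
N^{\gamma Q}\mu_{\wt g}\big(B(y_m,\delta_m/4)\big)\ge c\,e^{-\gamma\Omega_m}\mu_{h^{y_m,\delta_m/4}}(\D),
\]
and the last factor is positive with a fixed law. We can therefore choose $M$ so that, with probability at least $3/4$,
\begin{equation}\label{eq:success}
\mathcal L_\vartheta<MN^{-\xi Q}\quad\text{and}\quad\mu_{\wt g}\big(B(y_m,\delta_m/4)\big)\ge2M^{-1}N^{-\gamma Q}.
\end{equation}

\emph{Step 3: many rays.} Take $\vartheta=2\pi j/N$ for $1\le j\le N$. The corresponding disks $B(y_m,\delta_m/4)$ have radii less than $2/(3N)$ and centers at least $2/N$ apart, so they are disjoint. They lie in $\{3/8\le|w|<1\}$. By Markov's inequality, with probability at least $1/2$, at least $N/2$ of the angles satisfy \eqref{eq:success}. A path in $\D$ from one of the disks to $0$ stays in $\mathbf A_T$ until it first hits $\partial B(0,2e^{-T})$. So $\wt g$ is dense on this event.
\end{proof}

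We fix $M$ and $C_1$ as in Lemma~\ref{lem:dense}. The lemma will be used as follows. Suppose that $h^{x,s}$ is $(N,T)$-dense and that
\begin{equation}\label{eq:inner}
\diam\ol{B(x,2e^{-T}s)}\le N^{-\xi Q}\Lambda(x,s),
\end{equation}
where the diameter is measured with $D_h$. Let $\rho=(M+2)N^{-\xi Q}\Lambda(x,s)$. By scaling and the triangle inequality,
\begin{equation}\label{eq:bigball}
B(x,2e^{-T}s)\subseteq\CB_\rho(x)\quad\text{and}\quad\mu_h(\CB_\rho(x))\ge M^{-1}(M+2)^{-d}N\rho^d.
\end{equation}

\subsection{The covering argument}
Let $T$ be a large integer and $\epsilon=e^{-3T^2}$. Given $c_1>0$, call $x\in B(0,1/4)$ \emph{good} if there is $\rho\in(0,1/T]$ such that
\[
B(x,\epsilon)\subseteq\CB_\rho(x)\quad\text{and}\quad\mu_h(\CB_\rho(x))\ge c_1\phi(\rho),
\]
and \emph{bad} otherwise. Let $\p_x$ be the probability measure with density $\epsilon^{\gamma^2/2}e^{\gamma h_\epsilon(x)}$ with respect to $\p$. Under $\p_x$, the field in $\D$ has the law that $h-\gamma\log\max(|\cdot-x|,\epsilon)$ has under $\p$.

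\begin{lem}\label{lem:bad}
There is $c_1>0$ such that $\p_x[x\text{ is bad}]\le1/T$ for all large $T$ and all $x\in B(0,1/4)$.
\end{lem}
\begin{proof}
Let $N=\lfloor(2C_1)^{-1}\log T\rfloor$, and let $s_j=e^{-2Tj}$ for $1\le j\le T$. Under $\p_x$, the restriction of $h^{x,s_j}$ to $\D$ has the law that $h-\gamma\log\max(|\cdot|,\epsilon/s_j)$ has under $\p$. Note that $\epsilon/s_j\le e^{-T}$.

Let $F_j$ be the event that $h^{x,s_j}$ is $(N,T)$-dense. By Lemma~\ref{lem:dense}, $\p_x[F_j]\ge T^{-1/2}$. The event $F_j$ is determined by the field, modulo additive constant, in $\{e^{-T}s_j<|w-x|<2s_j\}$. Lemma~\ref{lem:mixing} remains true when a deterministic function is added to $h$. We apply it with $s=e^{-T}s_j$ and $t=2e^{-T}$ to separate $F_{j+1}$ from $F_1,\dots,F_j$. This gives
\[
\p_x\Big[\bigcap_{j\le T}F_j^c\Big]\le(1-T^{-1/2})^T+CTe^{-T}.
\]

By Lemma~\ref{lem:singular} with $s=2e^{-T}$, the $\p_x$-probability that \eqref{eq:inner} fails for some $s_j$ is at most $CTN^{\tau\xi Q}e^{-cT}$. Under $\p_x$, the variable $\xi^{-1}\log\Lambda(x,s_j)$ is Gaussian with mean $-2Tj(Q-\gamma)$ and variance $2Tj$. So, outside an event of probability $CTe^{-cT}$, all of the radii $\rho_j=(M+2)N^{-\xi Q}\Lambda(x,s_j)$ lie in $[e^{-T^3},1/T]$.

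For large $T$, the three exceptional probabilities sum to at most $1/T$. Off the exceptional events, \eqref{eq:bigball} holds for some $s_j$ and $\rho_j$, and $\ell(\rho_j)\le3\log T\le CN$. Hence $x$ is good if $c_1$ is a small enough constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
The disks $B(x,\epsilon)$ with $x\in\epsilon\Z^2\cap B(0,1/4)$ cover $\ol{U_0}$. We treat the bad and the good centers separately.

We have $\phi(r)\le\phi(\epsilon)+\ell(\epsilon)r^d$ for all $r\ge0$, and $\diam B(x,\epsilon)\le\Lambda(x,\epsilon)\Delta(x,\epsilon)$. Moreover $\Lambda(x,\epsilon)^d=\epsilon^2\,d\p_x/d\p$. The function added to the field under $\p_x$ attains its maximum at every point of $\partial B(x,\epsilon)$. So the law of $\Delta(x,\epsilon)$ under $\p_x$ is stochastically dominated by its law under $\p$. Fix $q\in(1,4/\gamma^2)$. By H\"older's inequality, \eqref{eq:diameter} and Lemma~\ref{lem:bad},
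\[
\E\big[(\diam B(x,\epsilon))^d\one_{\{x\text{ bad}\}}\big]\le\epsilon^2\,\E_x\big[\Delta(x,\epsilon)^{dq}\big]^{1/q}\,\p_x[x\text{ bad}]^{1-1/q}\le C\epsilon^2T^{-(1-1/q)}.
\]
Therefore
\[
\E\sum_{x\text{ bad}}\phi\big(\diam B(x,\epsilon)\big)\le C\epsilon^{-2}\phi(\epsilon)+C\log(3T^2)\,T^{-(1-1/q)}.
\]
Since $d>2$, this tends to $0$ as $T\to\infty$. Along a deterministic subsequence the sum tends to $0$ a.s., and then so does the largest diameter appearing in it.

For each good $x$, choose a ball $\CB_\rho(x)$ as in the definition. By the finite Vitali covering lemma, there is a disjoint subfamily $\CB_{\rho_i}(x_i)$ such that the balls $\CB_{3\rho_i}(x_i)$ cover all of the chosen balls. The distance $D_h(\ol{B(0,1/4)},\partial B(0,1/2))$ is positive, so for large $T$ all of the chosen balls lie in $B(0,1/2)$. Then
\[
\sum_i\phi(6\rho_i)\le6^dc_1^{-1}\sum_i\mu_h(\CB_{\rho_i}(x_i))\le6^dc_1^{-1}\mu_h(B(0,1/2)).
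\]
The balls $\CB_{3\rho_i}(x_i)$ have diameter at most $6/T$. Together with the bad disks they cover $\ol{U_0}$. Letting $T\to\infty$ along the subsequence completes the proof.
\end{proof}

\section{Uniqueness and identification of the measure}\label{sec:unique}

This section follows the scheme of \cite[Section~5]{msch}. The next definition plays the role of \cite[Definition~1.1]{msch}.

\begin{defin}\label{def:rule}
A \emph{covariant volume rule} assigns, in a measurable way, a Borel measure $\Xi_g$ to each field $g$ on a bounded simply connected domain, so that:
\begin{enumerate}[(i)]
\item $\Xi_g$ satisfies the locality, Weyl scaling and coordinate change rules stated for $\mu_g$ in Section~\ref{subsec:lqg};
\item $\E[\Xi_{h^0}(U_0)]<\infty$, where $h^0$ is a zero-boundary GFF on $\D$.
\end{enumerate}
\end{defin}

\begin{prop}\label{prop:unique}
For every covariant volume rule there is a deterministic $K\in[0,\infty)$ such that, for every field $g$ on a bounded simply connected domain, $\Xi_g=K\mu_g$ a.s.
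\end{prop}

\subsection{The intensity}

\begin{lem}\label{lem:intensity}
For every covariant volume rule there is $K\in[0,\infty)$ such that, if $h^V$ is a zero-boundary GFF on a bounded simply connected domain $V$, then
\[
\E[\Xi_{h^V}](dz)=K\CR(z;V)^{\gamma^2/2}dz=K\,\E[\mu_{h^V}](dz).
\]
\end{lem}
\begin{proof}
Let $m_V=\E[\Xi_{h^V}]$, and let $\psi\colon\D\to V$ be conformal. Then $h^V\circ\psi$ is a zero-boundary GFF on $\D$. Coordinate change and Weyl scaling give, for Borel $E\subseteq\D$,
\begin{equation}\label{eq:intensity}
m_V(\psi(E))=\int_E|\psi'|^{\gamma Q}\,dm_\D.
\end{equation}
Take $V=\D$. Every compact subset of $\D$ is covered by finitely many M\"obius images of $U_0$, so $m_\D$ is locally finite. By \cite[Lemma~5.1]{msch}, a locally finite measure on $\D$ which satisfies \eqref{eq:intensity} for all M\"obius automorphisms $\psi$ is a multiple of $(1-|z|^2)^{\gamma Q-2}dz$. This is the claim for $V=\D$. The general case follows from \eqref{eq:intensity}, since $\CR(\psi(z);V)=|\psi'(z)|(1-|z|^2)$.
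\end{proof}

\subsection{The martingale argument}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Let $K$ be as in Lemma~\ref{lem:intensity}. We first treat $g=h^0$. Remove from $\D$ the horizontal and vertical lines through the points of $2^{-n}\Z^2$, and let $\mathcal V_n$ be the set of components of what remains. They are convex, hence simply connected. By the Markov property,
\[
h^0=\Fh_n+\sum_{V\in\mathcal V_n}h^V,
\]
where the terms are independent and $\Fh_n$ is harmonic in each $V$. The $\sigma$-algebras $\CF_n=\sigma(\Fh_n)$ increase. For a test function $\chi$, the Poincar\'e inequality in each $V$ gives $\Var(h^0-\Fh_n,\chi)\le C4^{-n}\|\chi\|_{L^2}^2$. So the $\CF_n$ together generate $\sigma(h^0)$, up to null sets.

Let $E\subseteq\D$ be compact. By Lemma~\ref{lem:intensity}, $\Xi_{h^0}(E)$ is integrable and the lines a.s.\ carry no mass. By locality and Weyl scaling,
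\[
\Xi_{h^0}(E)=\sum_{V\in\mathcal V_n}\int_{E\cap V}e^{\gamma\Fh_n}\,d\Xi_{h^V}.
\]
The measures $\Xi_{h^V}$ are independent of $\CF_n$. Lemma~\ref{lem:intensity} therefore gives
\[
\E[\Xi_{h^0}(E)\mid\CF_n]=K\sum_{V\in\mathcal V_n}\int_{E\cap V}e^{\gamma\Fh_n(z)}\CR(z;V)^{\gamma^2/2}dz=K\,\E[\mu_{h^0}(E)\mid\CF_n],
\]
where the second equality is the same computation for $\mu$. By the martingale convergence theorem, $\Xi_{h^0}(E)=K\mu_{h^0}(E)$ a.s. Applying this to the rational rectangles shows that $\Xi_{h^0}=K\mu_{h^0}$ a.s.

The restriction of any field to a disk is a zero-boundary GFF on that disk plus a continuous function. By Definition~\ref{def:rule}(i), $\Xi_g=K\mu_g$ a.s.\ on each disk in the domain of $g$, and countably many disks cover the domain.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $h=h^0+\Fh$ in $\D$. By Lemma~\ref{lem:covariance},
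\[
\CH_{h^0}(\ol{U_0})\min_{\ol{U_0}}e^{\gamma\Fh}\le\CH_h(\ol{U_0}).
\]
The two factors on the left are independent, so Proposition~\ref{prop:finite} gives $\E[\CH_{h^0}(\ol{U_0})]<\infty$. By Lemma~\ref{lem:covariance} again, $\CH_g$ is a.s.\ locally finite for every field $g$, and $g\mapsto\CH_g$ is a covariant volume rule. Proposition~\ref{prop:unique} and locality show that $\CH_g=K\mu_g$ a.s.\ for every field, with $K<\infty$. By Lemmas~\ref{lem:upperdensity} and~\ref{lem:mass}, $0<\mu_h(U_0)\le C\CH_h(U_0)$ a.s. Hence $K>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volumes}]
(i) In $\D$ we have $\Theta_{h^0}=\Theta_h$, and the measures $\mu_{h^0}$ and $\mu_h$ are equivalent. By Lemmas~\ref{lem:covariance} and~\ref{lem:upperdensity}, $g\mapsto\Theta_g\mu_g$ is a covariant volume rule. By Proposition~\ref{prop:unique}, there is a deterministic $K'<\infty$ such that a.s.\ $\Theta_h=K'$ holds $\mu_h$-a.e. Lemma~\ref{lem:mass} and Theorem~\ref{thm:main} give $1\le tK$ for every $t>K'$. So $K'\ge1/K>0$.

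(ii) The upper limit in question is increasing in $E$. It does not change when distances are multiplied by a constant $\Lambda$ and areas by $\Lambda^d$. By translation and scaling, it is thus enough to consider $E=\ol{B(0,1/16)}$. The upper bound is then part of Lemma~\ref{lem:upperdensity}.

For the lower bound, let $n$ be large. Choose $n^2$ points $x\in E$ such that the disks $B(x,1/(100n))$ are disjoint. Let $s=n^{-5}$, $T=n$ and $N=\lfloor C_1^{-1}\log n\rfloor$. By Lemma~\ref{lem:dense} with $\sigma=0$, each $h^{x,s}$ is $(N,T)$-dense with probability at least $1/n$. Applying Lemma~\ref{lem:mixing} to each disk in turn, with $t=200n^{-4}$, shows that the probability that none of them is dense is at most $e^{-n}+Cn^{-2}$. By Lemma~\ref{lem:singular} with $\sigma=0$, the probability that \eqref{eq:inner} fails at one of the points is at most $Cn^2N^{\tau\xi Q}e^{-cn}$. The probability that $|h_s(x)|>2\log(1/s)$ at one of the points is at most $2n^2s^2$.

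These bounds are summable in $n$. So a.s., for all large $n$, \eqref{eq:bigball} holds at some $x\in E$ with
\[
s^{\xi(Q+2)}\le\Lambda(x,s)\le s^{\xi(Q-2)}.
\]
The corresponding radii $\rho$ tend to $0$ and satisfy $\log(1/\rho)\le CN$. Hence $\mu_h(\CB_\rho(x))\ge c\rho^d\log(1/\rho)$, as required.
\end{proof}

\end{document}
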